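\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\def\endproof{$\hfill \square$}
\def\Spec{\textup{Spec}}
\def\Pic{\textup{Pic}}
\def\Cl{\textup{Cl}}
\def\Ker{\textup{Ker}}
\def\im{\textup{Im}}
\def\Hom{\textup{Hom}}
\def\Ext{\textup{Ext}}
\def\Tr{\textup{Tr}}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}

\begin{document}
\title{Samuel's Cohen--Macaulay question for complete local rings of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf ABSTRACT.} Let $k$ be an algebraically closed field of characteristic $p>0$. We prove that all complete local unique factorization domains of dimension $3$ with residue field $k$ are Cohen--Macaulay if and only if $p\ge 7$. This answers a question of Samuel for this class of rings, for which the answer was known in residue characteristic $0$. For $p\ge 7$ it is enough to assume that the ring is normal, that its divisor class group is finite, and that its canonical class is trivial. For $p\in\{2,3,5\}$ we construct factorial isolated singularities of dimension $3$ and depth $2$, both in characteristic $p$ and in mixed characteristic.

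\section{Introduction}\label{S1}

We fix an algebraically closed field $k$ of characteristic $p>0$. The letter $R$ always denotes a complete noetherian normal local domain with residue field $k$. It may have characteristic $p$ or mixed characteristic $(0,p)$. Let $\m$ be its maximal ideal, $U:=\Spec(R)\setminus\{\m\}$ its punctured spectrum, $\Cl(R)$ its divisor class group, and $\omega_R$ its canonical module.

We write UFD for unique factorization domain. If $R$ is a UFD, then $\omega_R\simeq R$, and so $R$ is Cohen--Macaulay if and only if it is Gorenstein (see \cite{Mu}).

Samuel asked in \cite{S1} whether a noetherian UFD has to be Cohen--Macaulay. This is automatic in dimension at most $2$. Bertin found a counterexample of dimension $4$ and characteristic $2$ (see \cite{Be}). Fossum and Griffith showed that it remains a UFD after completion, and they gave complete examples of larger dimension in all positive characteristics (see \cite{FG1} and \cite{FG2}). Freitag and Kiehl gave examples of large dimension over $\mathbb C$ (see \cite{FK}). Without completeness there are also counterexamples of dimension $3$, by \cite{He}.

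In the other direction, results of Raynaud, Boutot, and Hartshorne--Ogus show that a complete local UFD of dimension at least $3$ with algebraically closed residue field of characteristic $0$ has depth at least $3$ (see \cite{HO}, \cite{Bo}, and the survey \cite{L2}). In particular, it is Gorenstein if its dimension is $3$. We know of no earlier result that decides the case of dimension $3$ for any positive residue characteristic. Our main theorem decides it for all of them.

\begin{thm}\label{T1}
The following two properties hold:

\medskip
{\bf (a)} If $p\ge 7$, then each complete noetherian local UFD of dimension $3$ with residue field $k$ is Gorenstein.

\smallskip
{\bf (b)} If $p\in\{2,3,5\}$, then there exists a complete noetherian local UFD of dimension $3$ and depth $2$ whose residue field is $k$ and whose punctured spectrum is regular. It can be chosen of characteristic $p$, and it can also be chosen of mixed characteristic $(0,p)$.
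\end{thm}

The primes $2$, $3$ and $5$ are exactly those for which a klt threefold singularity over $k$ can fail to be Cohen--Macaulay (see \cite{ABL}). For these primes Totaro constructed terminal singularities that are not Cohen--Macaulay, as quotients by $\mathbb Z/p\mathbb Z$ (see \cite{T}). Our examples are quotients by $\mathbb Z/p\mathbb Z$ too. What is new in (b) is that the class group of the complete ring vanishes.

Part (a) is a special case of the next theorem.

\begin{thm}\label{T2}
We assume that $p\ge 7$, that $\dim(R)=3$, that $\omega_R\simeq R$, and that $\Cl(R)$ is finite. Then $R$ is Gorenstein.
\end{thm}

One has to show that $H^1(U,\cO_U)=H^2_{\m}(R)$ is zero. In characteristic $0$ this module is the tangent space of the local Picard scheme, which is smooth, so a non-zero tangent vector yields infinitely many divisor classes. In characteristic $p$ Picard schemes need not be reduced. In fact, for each $p\ge 5$ there is a complete local UFD of dimension $p-1$ and depth $2$ with residue field $k$ (see Proposition \ref{P5}). Thus the proof has to use the dimension in an essential way.

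It has three ingredients. The first is the minimal model program for threefolds of \cite{BMP}, together with the depth results of \cite{BK}. They provide a modification $X$ of $\Spec(R)$ whose canonical sheaf is an ideal $\cO_X(-\Delta)$. The second is that line bundles on the closed subscheme $\Delta$ lift to $X$ (see Proposition \ref{P3}). Via a truncated exponential, this shows that the classes in $H^1(X,\cO_X)$ which vanish along $\lfloor\Delta/2\rfloor$ are zero when $\Cl(R)$ is finite, provided all coefficients of $\Delta$ are at least $2$. The third is duality, which in dimension $3$ pairs $H^1(U,\cO_U)$ with itself and has $\Delta/2$ as its center of symmetry. The only other possibility is that $\Delta$ is reduced, and we treat it by a parity argument.

Section \ref{S2} contains properties that hold for all modifications of $\Spec(R)$. Section \ref{S3} studies dlt modifications, and Theorem \ref{T2} is proved in Section \ref{S4}. Section \ref{S5} studies three weighted homogeneous derivations, from which the rings of Theorem \ref{T1} (b) are built in Section \ref{S6}. Section \ref{S7} concerns higher dimensions.

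The Gorenstein property descends along flat local homomorphisms, so Theorem \ref{T1} (a) gives the following consequence.

\begin{cor}\label{C1}
A noetherian local ring of dimension $3$ with perfect residue field of characteristic $p\ge 7$ is Gorenstein if the completion of its strict henselization is a UFD.
\end{cor}

For a coherent ideal $\cJ$ of $\cO_X$, let $X_{\cJ}$ be the closed subscheme it defines. For a Weil divisor $D$ on a normal scheme $X$, we view $\cO_X(D)$ as a sheaf of rational functions. Nefness and ampleness are always relative to $\Spec(R)$.

\section{Basic Properties of Modifications}\label{S2}

In this section we assume that $\dim(R)=3$ and that $\Cl(R)$ is finite. Let $\pi:X\rightarrow\Spec(R)$ be a projective birational morphism with $X$ normal and integral. Let $F$ be its reduced closed fiber and let $\cI$ be the ideal of $F$. As $F$ is connected, we have $H^0(F,\cO_F)=k$. For a coherent ideal $\cJ$ of $\cO_X$ let
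$$\Phi(\cJ):=\im\big(H^1(X,\cJ)\rightarrow H^1(X,\cO_X)\big).$$

\subsection{Divisors and cohomology}\label{SS21}

We will use the negativity lemma (see \cite{BMP}, Sect. 2): if $D$ is an exceptional $\mathbb Q$-Cartier divisor on $X$ and $-D$ is nef, then $D\ge 0$.

\begin{fact}\label{F1}
The following four properties hold:

\medskip
{\bf (a)} The group $\Pic(X)$ is finitely generated, and the kernel $\Pi$ of the restriction $\Pic(X)\rightarrow\Pic(F)$ is finite.

\smallskip
{\bf (b)} There exists an effective Cartier divisor $A$ on $X$ such that $-A$ is ample and the support of $A$ is the exceptional locus of $\pi$.

\smallskip
{\bf (c)} For each coherent $\cO_X$-module $\mathcal F$, the $R$-module $H^2(X,\mathcal F)$ has finite length and $H^3(X,\mathcal F)=0$.

\smallskip
{\bf (d)} We have $\bigcap_{n\ge 1}\Phi(\m^n\cO_X)=0$.
\end{fact}

\noindent
{\bf Proof:} The kernel of $\Cl(X)\rightarrow\Cl(R)$ is generated by the exceptional prime divisors, so $\Pic(X)\subset\Cl(X)$ is finitely generated. An element of $\Pi$ that maps to zero in $\Cl(R)$ is represented by a numerically trivial exceptional divisor, and such a divisor is zero by the negativity lemma. Thus $\Pi$ embeds into $\Cl(R)$, and (a) holds.

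Some power of an ample line bundle maps to zero in $\Cl(R)$, and hence is $\cO_X(-A)$ with $A$ exceptional. The negativity lemma gives $A\ge 0$. Each curve in a fiber of $\pi$ has negative intersection with $A$ and therefore lies in its support. This proves (b).

The fibers of $\pi$ have dimension at most $2$, and at most $1$ over $U$. This gives (c). Part (d) follows from the theorem on formal functions.\endproof

\subsection{From cohomology classes to line bundles}\label{SS22}

The next proposition is our substitute for the exponential sequence. The comparison of two connecting maps in its proof goes back to Oort (see \cite{O}). The study of class groups via thickenings of the closed fiber is classical for surfaces (see \cite{L1}).

\begin{prop}\label{P1}
Let $\cJ\supset\cK\supset\cK'$ be coherent ideals of $\cO_X$ whose radical is $\cI$. We assume that the following two conditions hold:

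\medskip\noindent
{\bf (i)} we have $\cJ^p\subset\cK'$;

\smallskip\noindent
{\bf (ii)} each line bundle on $X_{\cK}$ that lifts to $X_{\cK'}$ also lifts to $X$.

\medskip
Then $\Phi(\cJ)=\Phi(\cK)$.
\end{prop}

\noindent
{\bf Proof:} The ideals $\cJ_i:=\cI^i\cJ+\cK$ decrease from $\cJ$ to $\cK$ in finitely many steps, and $\cI\cJ_i\subset\cJ_{i+1}$. It suffices to show that $\Phi(\cJ_i)=\Phi(\cJ_{i+1})$. The sheaf $\mathcal M:=\cJ_i/\cJ_{i+1}$ is an $\cO_F$-module and an ideal of square zero. The maps $f\mapsto f$ and $f\mapsto 1+f$ induce homomorphisms
$$\alpha:H^1(X,\mathcal M)\rightarrow H^1(X,\cO_X/\cJ_{i+1}),\qquad\beta:H^1(X,\mathcal M)\rightarrow\Pic(X_{\cJ_{i+1}}).$$

We check that $\Ker(\alpha)=\Ker(\beta)$. Let $\Lambda:=H^0(X,\cO_X/\cJ_i)$. The two kernels are the images of the connecting maps $\partial:\Lambda\rightarrow H^1(X,\mathcal M)$ and $\partial^{\times}:\Lambda^{\times}\rightarrow H^1(X,\mathcal M)$. For $u\in\Lambda$ let $\bar u\in k$ be its restriction to $F$. If $u$ is a unit with local lifts $u_\mu$, then the identity $u_\mu u_\nu^{-1}-1=(u_\mu-u_\nu)u_\nu^{-1}$ gives $\partial^{\times}(u)=\bar u^{-1}\partial(u)$. As $\partial$ is $R$-linear, its image is a $k$-vector subspace, so it contains the image of $\partial^{\times}$. Conversely, if $u\in\Lambda$ and $r\in R$ lifts $\bar u$, then $\partial(u)=\partial(1+u-r)=\partial^{\times}(1+u-r)$. So the kernels agree.

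Let $V$ be the image of $H^1(X,\cJ_i)$ in $H^1(X,\mathcal M)$; it is a $k$-vector space. By (i), the rule $f\mapsto\sum_{j=0}^{p-1}f^j/j!$ defines a homomorphism of sheaves of groups $\cJ_i\rightarrow(\cO_X/\cK')^{\times}$. Modulo $\cJ_{i+1}$ it is $f\mapsto 1+f$. Thus each element of $\beta(V)$ lifts to $X_{\cK'}$ and hence, by (ii), to $X$. The lift is trivial on $F$, so it belongs to the finite group $\Pi$. Therefore $\beta(V)$ is finite.

It follows that the $k$-vector space $\alpha(V)$ is finite, and so it is zero. This means that $\Phi(\cJ_i)$ maps to zero in $H^1(X,\cO_X/\cJ_{i+1})$, i.e., that $\Phi(\cJ_i)=\Phi(\cJ_{i+1})$.\endproof

\subsection{A finiteness property}\label{SS23}

We do not assume that $U$ is regular. The following lemma will control its singularities.

\begin{lemma}\label{L1}
The $R$-module $H^1(X,\cO_X)$ has finite length.
\end{lemma}

\noindent
{\bf Proof:} Let $\cJ_n:=\m^n\cO_X$ and $X_n:=X_{\cJ_n}$. By \cite{G1}, Cor. 3.3.2, the graded module $\bigoplus_n H^2(X,\cJ_n)$ is finitely generated over the Rees algebra $\bigoplus_n\m^n$. Its homogeneous components have finite length, so they are all annihilated by one power $\m^c$. For large $n$, finite generation also shows that the image of $H^2(X,\cJ_{n+c})\rightarrow H^2(X,\cJ_n)$ is $\m^cH^2(X,\cJ_n)=0$. As $H^2(X,-)$ is right exact on coherent sheaves, the map
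$$H^2(X,\cJ_{n+c}/\cJ_{n+c+1})\rightarrow H^2(X,\cJ_n/\cJ_{n+c+1})$$
is zero for large $n$.

Let $n>c$ be large and let $\mathcal L_n$ be a line bundle on $X_{n+c}$. The displayed map sends the obstruction to lifting $\mathcal L_n$ to $X_{n+c+1}$ to the obstruction to lifting $\mathcal L_n|_{X_n}$ to $X_{n+c+1}$. Hence there is a line bundle $\mathcal L_{n+1}$ on $X_{n+c+1}$ which agrees with $\mathcal L_n$ on $X_n$. Repeating this, we obtain a compatible system $(\mathcal L_j|_{X_j})_{j\ge n}$. By Grothendieck's existence theorem (see \cite{G1}, Thm. 5.1.4), $\mathcal L_n|_{X_n}$ lifts to $X$.

Thus for large $n$, Proposition \ref{P1} applies to the ideals $\cJ_n\supset\cJ_{n+1}\supset\cJ_{2n}$ and gives $\Phi(\cJ_n)=\Phi(\cJ_{n+1})$. By Fact \ref{F1} (d), $\Phi(\cJ_n)=0$ for large $n$. As $\Phi(\cJ_n)$ contains $\m^nH^1(X,\cO_X)$, the lemma follows.\endproof

\subsection{A parity lemma}\label{SS24}

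\begin{lemma}\label{L2}
We assume that $p>2$ and that $\omega_R\simeq R$. If the $R$-module $H^1(U,\cO_U)$ is cyclic, then it is zero.
\end{lemma}

\noindent
{\bf Proof:} Let $\xi$ be a generator and let $0\rightarrow\cO_U\rightarrow\mathcal V\rightarrow\cO_U\rightarrow 0$ be the extension it defines. Up to sign, the connecting map $H^1(U,\cO_U)\rightarrow H^2(U,\cO_U)$ is the cup product with $\xi$. As $2$ is invertible, we have $\xi\cup\xi=0$, so this map is zero. Therefore $H^2(U,\cO_U)\rightarrow H^2(U,\mathcal V)$ is injective.

The $R$-module $M:=H^0(U,\mathcal V)$ is finitely generated, and the last map is $H^3_{\m}(R)\rightarrow H^3_{\m}(M)$. By local duality, $\Hom(M,\omega_R)\rightarrow\Hom(R,\omega_R)$ is surjective. As $\omega_R\simeq R$, the inclusion $R\rightarrow M$ has a retraction. Hence the extension splits and $\xi=0$.\endproof

\section{On dlt modifications}\label{S3}

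In this section $R$ satisfies the hypotheses of Theorem \ref{T2}. We rely on two known results. They are the only steps that need $p\ge 7$ rather than $p>2$.

\begin{fact}\label{F2}
{\bf (a)} There exists a projective birational morphism $\pi:X\rightarrow\Spec(R)$, with $X$ normal and $\mathbb Q$-factorial and with reduced exceptional divisor $E$, such that the pair $(X,E)$ is dlt and $K_X+E$ is nef.

\smallskip
{\bf (b)} For each integral Weil divisor $D$ on such an $X$, the sheaf $\cO_X(D)$ is Cohen--Macaulay. In particular, $X$ is Cohen--Macaulay.
\end{fact}

Part (a) is the existence of dlt modifications. One obtains $X$ by running the minimal model program over $\Spec(R)$ for a log resolution endowed with its reduced exceptional divisor (see \cite{BMP}, Sect. 9). Part (b) is \cite{BK}, Thms. 1.3 and 3.1. These theorems apply to all $\mathbb Q$-Cartier integral divisors on an excellent dlt threefold pair which has a dualizing complex and whose closed points have perfect residue fields of characteristic greater than $5$.

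We fix such an $X$ and use the notation of Section \ref{S2}. If $\pi$ is an isomorphism, then $R$ is Cohen--Macaulay by Fact \ref{F2} (b). {\it From now on we assume that $\pi$ is not an isomorphism.}

\subsection{The canonical ideal}\label{SS31}

We take $K_X$ to be the divisor of the rational section of $\omega_X$ defined by a generator $\theta$ of $\omega_R$. It is an exceptional integral divisor. Let $\Delta:=-K_X$.

\begin{lemma}\label{L3}
The morphism $\pi$ is an isomorphism over $U$ and we have $E=F$. Moreover, either $\Delta=F$ or $\Delta\ge 2F$.
\end{lemma}

\noindent
{\bf Proof:} Let $B:=\Delta-E$. As $-B$ is nef, we have $B\ge 0$. So $\theta$ has a pole along each component of $E$.

By Lemma \ref{L1} and Fact \ref{F1} (c), we have $R\pi_*\cO_X=\cO_U$ over $U$. As $U$ and $X$ are Cohen--Macaulay, duality gives $\pi_*\omega_X=\omega_U$ over $U$. Thus $\theta$ has no pole on $\pi^{-1}(U)$, and so $E\subset F$. By Fact \ref{F1} (b), $E$ is the whole exceptional locus. It is non-empty and $F$ is connected, so $E=F$.

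Suppose that the support of $B$ is neither empty nor $F$. As $F$ is connected, some curve in $F$ meets this support without being contained in it. It has positive intersection with $B$, which contradicts the nefness of $-B$. As $B$ is integral, either $B=0$ or $B\ge F$.\endproof

\medskip
We identify $U$ with $X\setminus F$, and $\omega_X$ with the ideal $\cO_X(-\Delta)$, whose radical is $\cI=\cO_X(-F)$. For an integral divisor $D$ supported on $F$, let
$$\rho_D:H^1(X,\cO_X(D))\rightarrow H^1(U,\cO_U)$$
be the restriction map.

\subsection{Duality}\label{SS32}

\begin{lemma}\label{L4}
For each integral divisor $D$ supported on $F$, the following two properties hold:

\medskip
{\bf (a)} The modules $H^i_F(X,\cO_X(D))$ and $H^{3-i}(X,\cO_X(K_X-D))$ are Matlis dual to each other.

\smallskip
{\bf (b)} If $\rho_{K_X-D}$ is zero, then $\rho_D$ is surjective.
\end{lemma}

\noindent
{\bf Proof:} Let $C:=R\Gamma(X,\cO_X(D))$ and $C':=R\Gamma(X,\cO_X(K_X-D))$. By Fact \ref{F2} (b), we have $R\mathcal{H}om(\cO_X(D),\omega_X)=\cO_X(K_X-D)$. Grothendieck duality and local duality therefore identify the Matlis dual $(R\Gamma_{\m}C)^{\vee}$ with $C'[3]$. This is (a).

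The dual of the natural map $R\Gamma_{\m}C\rightarrow C$ is a map $C^{\vee}\rightarrow C'[3]$. Its source has $\m$-power torsion cohomology. Its cone is a shift of $R\Gamma(U,\cO_U)^{\vee}$, on which $R\Gamma_{\m}$ vanishes because $k\otimes^L_R R\Gamma(U,\cO_U)=0$. So this map is isomorphic to the natural map $R\Gamma_{\m}C'[3]\rightarrow C'[3]$. In particular, the two maps
\begin{gather*}
H^1_F(X,\cO_X(K_X-D))\rightarrow H^1(X,\cO_X(K_X-D)),\\
H^2_F(X,\cO_X(D))\rightarrow H^2(X,\cO_X(D))
\end{gather*}
are dual to each other. If $\rho_{K_X-D}=0$, then the first is surjective. Hence the second is injective, which means that $\rho_D$ is surjective.\endproof

\subsection{A vanishing theorem}\label{SS33}

Let $A$ be as in Fact \ref{F1} (b); its support is $F$. The Grauert--Riemenschneider vanishing theorem fails for threefolds in every positive characteristic. We need only its part of top degree, for which the negativity argument familiar from surfaces suffices.

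\begin{prop}\label{P2}
For each real number $t\ge 0$ we have
$$H^2(X,\cO_X(K_X-\lfloor tA\rfloor))=0.$$
\end{prop}

\noindent
{\bf Proof:} We write $A=\sum_i a_iF_i$, where the $F_i$'s are the components of $F$ and $a_i>0$. On real divisors supported on $F$ we consider the symmetric bilinear form $\langle D_1,D_2\rangle:=D_1\cdot D_2\cdot(-A)$. We have $\langle F_i,F_j\rangle\ge 0$ for $i\ne j$, and $\langle A,F_i\rangle<0$ for all $i$. For $D_0=\sum_i c_ia_iF_i$ we have
$$\langle D_0,D_0\rangle=\sum_i c_i^2a_i\langle A,F_i\rangle-\sum_{i<j}(c_i-c_j)^2a_ia_j\langle F_i,F_j\rangle.$$
So the form is negative definite.

Let $D:=\lfloor tA\rfloor$ and let $\iota:U\rightarrow X$ be the open embedding. By Lemma \ref{L4} (a), it suffices to show that
$$H^1_F(X,\cO_X(D))=H^0(X,\iota_*\cO_U/\cO_X(D))$$
is zero. Suppose it has a non-zero element. We represent this element by local sections $s_\mu$ of $\iota_*\cO_U$ whose differences are sections of $\cO_X(D)$. Let $Z$ be the smallest effective integral divisor such that all $s_\mu$'s are sections of $\cO_X(D+Z)$. It is non-zero and supported on $F$.

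Let $m\ge 1$ be such that $m(D+Z)$ is Cartier, and let $F_i$ be a component of $Z$. At the generic point of $F_i$, the $s_\mu$'s defined there generate $\cO_X(D+Z)$ and agree modulo $\cO_X(D+Z-F_i)$. So the restrictions of the $s_\mu^m$'s glue to a non-zero section of the line bundle $\cO_X(m(D+Z))|_{F_i}$. Therefore $\langle D+Z,F_i\rangle\ge 0$.

We write $D+Z=tA+Z_+-Z_-$, with $Z_+$ and $Z_-$ effective and without common components. The coefficients of $tA-D$ lie in $[0,1)$, so $Z_+$ has the same support as $Z$. We get
$$0\le\langle D+Z,Z_+\rangle=t\langle A,Z_+\rangle+\langle Z_+,Z_+\rangle-\langle Z_-,Z_+\rangle<0,$$
a contradiction.\endproof

\subsection{Lifting line bundles from $\Delta$}\label{SS34}

We view $\Delta$ as the closed subscheme of $X$ defined by the ideal $\omega_X$.

\begin{prop}\label{P3}
The restriction $\Pic(X)\rightarrow\Pic(\Delta)$ is surjective, and we have $\Phi(\omega_X)=0$.
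\end{prop}

\noindent
{\bf Proof:} Let $a$ be the largest coefficient of $A$. For $n\ge 0$ let
$$\cK_n:=\cO_X(K_X-\lfloor nA/a\rfloor).$$
These ideals have radical $\cI$, they are cofinal with the ideals $\m^n\cO_X$, and $\cK_0=\omega_X$. We have $\cI\cK_n\subset\cK_{n+1}$ and hence $\cK_n^2\subset\cK_{n+1}$.

The obstruction to lifting a line bundle from $X_{\cK_n}$ to $X_{\cK_{n+1}}$ lies in $H^2(X,\cK_n/\cK_{n+1})$. This group is a quotient of $H^2(X,\cK_n)$, which is zero by Proposition \ref{P2}. By Grothendieck's existence theorem, $\Pic(X)\rightarrow\Pic(X_{\cK_n})$ is surjective for all $n\ge 0$.

Now Proposition \ref{P1}, applied with $(\cJ,\cK,\cK')=(\cK_n,\cK_{n+1},\cK_{n+1})$, shows that $\Phi(\cK_n)$ does not depend on $n$. It is zero by Fact \ref{F1} (d).\endproof

\section{Proof of Theorem \ref{T2}}\label{S4}

As $R$ is normal and $\omega_R\simeq R$, it suffices to show that $H^2_{\m}(R)=H^1(U,\cO_U)$ is zero. We keep the notation of Section \ref{S3}. By Lemma \ref{L3}, there are two cases.

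\medskip
{\bf Case 1: $\Delta\ge 2F$.} The ideal $\cJ:=\cO_X(-\lfloor\Delta/2\rfloor)$ has radical $\cI$. We have $3\lfloor d/2\rfloor\ge d$ for each integer $d\ge 2$, so $\cJ^p\subset\cJ^3\subset\omega_X\subset\cJ$. By Proposition \ref{P3}, we can apply Proposition \ref{P1} with $\cK=\cK'=\omega_X$, and we get
$$\Phi(\cJ)=\Phi(\omega_X)=0.$$
In particular, $\rho_{-\lfloor\Delta/2\rfloor}=0$.

Let $D:=-\lceil\Delta/2\rceil$. Then $K_X-D=-\lfloor\Delta/2\rfloor$, so $\rho_D$ is surjective by Lemma \ref{L4} (b). But $\cO_X(D)\subset\cJ$, so $\rho_D$ factors through $\rho_{-\lfloor\Delta/2\rfloor}$ and is zero. Thus $H^1(U,\cO_U)=0$.

\medskip
{\bf Case 2: $\Delta=F$.} We use the short exact sequence
$$0\rightarrow\omega_X\rightarrow\cO_X\rightarrow\cO_F\rightarrow 0.$$
The map $H^0(X,\cO_X)=R\rightarrow H^0(F,\cO_F)=k$ is surjective. Hence $H^0(X,\omega_X)=\m$ and $H^1(X,\omega_X)\simeq\Phi(\omega_X)=0$. Also $H^2(X,\omega_X)=0$ by Proposition \ref{P2}. Therefore
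$$H^i(X,\cO_X)\simeq H^i(F,\cO_F)\quad\textup{for}\quad i\in\{1,2\}.$$

As $H^1(X,\omega_X)=0$, the module $H^1_F(X,\omega_X)$ is the cokernel of the map $H^0(X,\omega_X)\rightarrow H^0(U,\cO_U)$, and so it is $R/\m=k$. By Lemma \ref{L4} (a), we get $\dim_k H^2(F,\cO_F)=1$.

By Proposition \ref{P3} and Fact \ref{F1} (a), the group $\Pic(F)$ is finitely generated. The $k$-points of a connected commutative algebraic group of positive dimension form an infinite group which is divisible by all primes other than $p$, and such a group is not finitely generated. Hence the Picard scheme of $F$ has dimension $0$. Its tangent space at the origin is $H^1(F,\cO_F)$, and $H^2(F,\cO_F)$ is an obstruction space. Its dimension is therefore at least
$$\dim_k H^1(F,\cO_F)-\dim_k H^2(F,\cO_F)$$
(see \cite{Ha}, Sects. 6 and 11). We conclude that $H^1(X,\cO_X)$ has length at most $1$.

As $\rho_{K_X}=0$, the map $\rho_0:H^1(X,\cO_X)\rightarrow H^1(U,\cO_U)$ is surjective by Lemma \ref{L4} (b). So $H^1(U,\cO_U)$ is cyclic, and it is zero by Lemma \ref{L2}.

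\medskip
This proves Theorem \ref{T2}, and with it Theorem \ref{T1} (a).\endproof

\section{On three derivations}\label{S5}

In this section and the next one, $p\in\{2,3,5\}$. We grade $P:=k[x,y,z]$ by giving the variables the weights $w_x$, $w_y$, $w_z$ of the table below. The table also defines a $k$-linear derivation $\delta$ of $P$ which is homogeneous of degree $e$.
$$\begin{array}{c|ccc|c|c}
p&\delta x&\delta y&\delta z&(w_x,w_y,w_z)&e\\\hline
2&y^2&z^2&x^4&(7,11,13)&15\\
3&y&z^3&x^3&(5,13,7)&8\\
5&y&z&x^5&(3,7,11)&4
\end{array}$$
Let $w:=w_x+w_y+w_z$. The following four properties can be read off from the table:

\medskip\noindent
{\bf (i)} $\delta^p=0$ (as $\delta^p$ is a derivation which kills $x$, $y$ and $z$);

\smallskip\noindent
{\bf (ii)} the only common zero of $\delta x$, $\delta y$ and $\delta z$ is the origin;

\smallskip\noindent
{\bf (iii)} $\frac{\partial}{\partial u}(\delta u)=0$ for each $u\in\{x,y,z\}$;

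\smallskip\noindent
{\bf (iv)} $w=pe+1$, and $P$ contains no monomial of degree $e$.

\medskip
We consider the graded subquotients
$$\mathcal H:=\Ker(\delta^{p-1})/\im(\delta)\quad\textup{and}\quad\mathcal H':=\Ker(\delta)/\im(\delta^{p-1})$$
of $P$.

\begin{prop}\label{P4}
The $k$-vector spaces $\mathcal H$ and $\mathcal H'$ are finite dimensional, and $\mathcal H_n=0$ for all $n\ge e$.
\end{prop}

\noindent
{\bf Proof:} The ring $P$ is free of finite rank over $T:=k[x^p,y^p,z^p]$, and $\delta$ is $T$-linear. Let $\mathfrak q$ be a prime ideal of $T$ other than the origin. The ring $P_{\mathfrak q}$ is local, and by (ii) there is a variable $u$ such that $\delta u$ is a unit in it. The Leibniz rule gives
$$\sum_{j=0}^{p-1}\binom{p-1}{j}(-u)^{p-1-j}\,\delta^{p-1}(u^j)=(p-1)!\,(\delta u)^{p-1}.$$
So some $\delta^{p-1}(u^j)$ is a unit. It is killed by $\delta$, and hence $t:=\delta^{p-2}(u^j)/\delta^{p-1}(u^j)$ satisfies $\delta t=1$. By Taylor's formula, $P_{\mathfrak q}$ is free over the kernel of $\delta$ with basis $1,t,\ldots,t^{p-1}$, and $\delta$ acts as $d/dt$. Thus $\mathcal H_{\mathfrak q}=\mathcal H'_{\mathfrak q}=0$. This proves the first assertion.

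The monomials with all exponents less than $p$ form a basis of $P$ over $T$. Let $\tau:P\rightarrow T$ be the coefficient of $(xyz)^{p-1}$. The pairing $(f,g)\mapsto\tau(fg)$ is perfect, and it identifies $\Hom_T(P,T)$ with $P((p-1)w)$. Here $M(j)_n:=M_{n+j}$. By (iii) we have $\delta f=\sum_u\frac{\partial}{\partial u}(f\,\delta u)$, so $\tau\circ\delta=0$. Therefore the adjoint of $\delta$ is $-\delta$.

Let $C$ be the complex of graded free $T$-modules
$$\cdots\xrightarrow{\delta^{p-1}}P\xrightarrow{\;\delta\;}P(e)\xrightarrow{\delta^{p-1}}P(pe)\xrightarrow{\;\delta\;}P(pe+e)\xrightarrow{\delta^{p-1}}\cdots$$
with $C^0=P$. Then $H^1(C)=\mathcal H(e)$, and the previous paragraph gives
$$H^2(\Hom_T(C,T))\simeq\mathcal H((p-1)w+pe).$$
The ring $T$ is regular of dimension $3$ and the cohomology modules of $C$ have finite length. So the hyperext spectral sequence degenerates, and
$$H^2(\Hom_T(C,T))\simeq\Ext^3_T(H^1(C),T)\simeq\Hom_k(\mathcal H(e),k)(pw).$$
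Comparing degrees, we find that $\mathcal H_n$ is dual to $\mathcal H_{(p+1)e-w-n}$. By (iv) this is $\mathcal H_{e-1-n}$, which is zero for $n\ge e$.\endproof

\section{Proof of Theorem \ref{T1} (b)}\label{S6}

Let $G$ be a cyclic group of order $p$ with generator $\sigma$. When $G$ acts on a ring, let $\Tr(f):=\sum_{i=0}^{p-1}\sigma^i(f)$ and $N(f):=\prod_{i=0}^{p-1}\sigma^i(f)$. We will construct an action of $G$ on a regular local ring for which the leading term of $\sigma-1$ is $\delta$.

\subsection{A descent lemma}\label{SS61}

The following lemma is standard and holds for all $p$; cf. \cite{S2} for (a) and \cite{Fo} for (b).

\begin{lemma}\label{L5}
Let $S$ be a complete noetherian local UFD of depth at least $3$ with residue field $k$ and maximal ideal $\n$. Let $G$ act on $S$ by $W(k)$-algebra automorphisms in such a way that $(\sigma-1)S$ generates an $\n$-primary ideal. Then $R:=S^G$ is a complete noetherian normal local domain with residue field $k$ and of the same dimension as $S$, and the punctured spectrum $U_S$ of $S$ is an \'etale Galois cover of $U$. Moreover:

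\medskip
{\bf (a)} If $H^1(G,S^{\times})=0$, then $R$ is a UFD.

\smallskip
{\bf (b)} If $H^1(G,S)\ne 0$, then $R$ has depth $2$.
\end{lemma}

\noindent
{\bf Proof:} Each element of $\n$ is a root of the monic polynomial whose roots are its conjugates, and the other coefficients of this polynomial lie in $\n\cap R$. Applying this to generators of $\n$, we see that $S$ is finite over a subring of $R$ which is a quotient of a power series ring over $W(k)$. This gives the assertions on $R$. The inertia groups at the points of $U_S$ are trivial, so $U_S\rightarrow U$ is \'etale and Galois.

The pullback to $S$ of a prime divisor of $R$ is the divisor of some $f\in S$, and $\sigma(f)/f$ is a unit of norm $1$. If $H^1(G,S^{\times})=0$, then after multiplying $f$ by a unit we have $f\in R$. The prime divisor is then the divisor of $f$. This proves (a).

We have $H^0(U_S,\cO_{U_S})=S$ and $H^1(U_S,\cO_{U_S})=0$. The Hochschild--Serre spectral sequence gives $H^2_{\m}(R)=H^1(U,\cO_U)\simeq H^1(G,S)$, and (b) follows.\endproof

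\subsection{The action}\label{SS62}

We adjoin the norms of the coordinates as extra variables, as in the actions studied in \cite{A} and \cite{LS}. Let $\zeta$ be a primitive $p$-th root of unity and let $O:=W(k)[\zeta]$. Its uniformizer $\varpi:=\zeta-1$ is such that $\varpi^{p-1}$ is $p$ times a unit. On
$$\tilde S:=O[[x,y,z,n_x,n_y,n_z]]$$
we consider the continuous automorphism $\sigma$ that fixes $O$, $n_x$, $n_y$ and $n_z$ and acts on the other variables as follows:
$$\begin{array}{c|lll}
p&\sigma(x)&\sigma(y)&\sigma(z)\\\hline
2&\zeta x+n_y&\zeta y+n_z&\zeta z+n_x^2\\
3&\zeta x+y&\zeta^2y+n_z&\zeta z+n_x\\
5&\zeta x+y&\zeta^2y+z&\zeta^3z+n_x
\end{array}$$
Each of $x$, $y$ and $z$ lies in a $\sigma$-stable free $O$-submodule on which $\sigma$ is triangular, with distinct $p$-th roots of unity on the diagonal. For instance, for $p=3$ we take the submodules with bases $(x,y,n_z)$ and $(z,n_x)$. Hence $\sigma^p=1$.

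By Proposition \ref{P4}, we can fix an integer $M>(p-1)e$ such that $\mathcal H'_n=0$ for all $n\ge M$. For $\epsilon\in\{0,1\}$ let
$$S:=\tilde S/\big(n_x-N(x),\;n_y-N(y),\;n_z-N(z),\;\varpi-\epsilon n_x^M\big).$$
The four relations are $G$-invariant. Modulo the square of the maximal ideal of $\tilde S$ they are $n_x$, $n_y$, $n_z$ and $\varpi$. Therefore $G$ acts on $S$, and $S$ is a regular local ring of dimension $3$ whose maximal ideal is $\n=(x,y,z)$.

If $\epsilon=0$, then $S$ has characteristic $p$. If $\epsilon=1$, then $\varpi=N(x)^M$ is non-zero in the domain $S$, so $S$ has mixed characteristic $(0,p)$.

\subsection{Leading terms}\label{SS63}

Let $S_{\ge n}$ be the ideal of $S$ generated by the monomials in $x$, $y$, $z$ of weight at least $n$. The associated graded ring is $P$. Let $v$ be the corresponding valuation, with $v(0)=\infty$. We have $v(\varpi)\ge M$ and $v(p)\ge M$.

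\begin{lemma}\label{L6}
For each $n\ge 0$, the operator $\sigma-1$ maps $S_{\ge n}$ into $S_{\ge n+e}$, and the operator $\Tr$ maps $S_{\ge n}$ into $S_{\ge n+(p-1)e}$. The induced endomorphisms of $P$ are $\delta$ and $\delta^{p-1}$ (respectively).
\end{lemma}

\noindent
{\bf Proof:} Let $r>0$ be the minimum of $v(n_u)/(pw_u)$ for $u\in\{x,y,z\}$. By the table, each $\sigma^i(u)$ is an $O$-linear combination of $u$, of variables of weight at least $w_u+e$, and of one monomial in $n_x$, $n_y$, $n_z$. This monomial has valuation at least $r(w_u+e)$. As $n_u=N(u)$, we get
$$v(n_u)\ge p\min\{w_u,\,r(w_u+e)\}.$$
For a variable $u$ at which the minimum $r$ is attained, this forces $r\ge 1$.

It follows that each $\sigma^i(u)$ has initial form $u$, so $n_u$ has initial form $u^p$. As $v(\varpi)>e$, a comparison of the two tables shows that $\sigma(u)-u$ has initial form $\delta u$. The assertions on $\sigma-1$ follow for monomials. They follow in general by $W(k)$-linearity and continuity.

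In $\mathbb Z[G]$ we have $\Tr\equiv(\sigma-1)^{p-1}$ modulo $p$. As $v(p)>(p-1)e$, the assertions on $\Tr$ follow as well.\endproof

\medskip
By property (ii) of Section \ref{S5}, the elements $\sigma(u)-u$ generate an $\n$-primary ideal. So Lemma \ref{L5} applies. The ring $R:=S^G$ has dimension $3$, and its punctured spectrum is regular. It remains to compute two cohomology groups.

\subsection{The ring $R$ is a UFD}\label{SS64}

We have to show that each unit $g\in S$ with $N(g)=1$ is of the form $\sigma(h)/h$ with $h\in S^{\times}$. The residue of $g$ is a $p$-th root of unity in $k$, so $g=1+f$ with $f\in\n$. We can assume that $f\ne 0$. Let $n:=v(f)\ge 1$ and let $\bar f\in P_n$ be the initial form of $f$.

The group $G$ permutes freely its non-empty proper subsets. So expanding the norm gives
$$0=N(1+f)-1=\Tr(f)+\Tr(f')+N(f),$$
where $f'$ is a sum of products of at least two conjugates of $f$. By Lemma \ref{L6} we have
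$$v(\Tr(f))\ge n+(p-1)e,\quad v(\Tr(f'))\ge 2n+(p-1)e,\quad v(N(f))=pn.$$
If $n<e$, then $N(f)$ has strictly smaller valuation than the other two terms, which is impossible. We have $n\ne e$ by property (iv) of Section \ref{S5}. Thus $n>e$, so $pn>n+(p-1)e$, and we get $\delta^{p-1}\bar f=0$.

By Proposition \ref{P4}, there exists $f_1\in S_{\ge n-e}$ whose class in $P_{n-e}$ is mapped to $\bar f$ by $\delta$. The unit $h_1:=1+f_1$ satisfies $\sigma(h_1)/h_1\equiv g$ modulo $S_{\ge n+1}$. We replace $g$ by $gh_1/\sigma(h_1)$ and repeat. This yields units $h_j\in 1+S_{\ge n-e+j-1}$ for $j\ge 1$. Their product converges to a unit $h$ with $\sigma(h)/h=g$. Hence $H^1(G,S^{\times})=0$, and $R$ is a UFD by Lemma \ref{L5} (a).

\subsection{The ring $R$ has depth $2$}\label{SS65}

We first check that each $g\in R$ with $v(g)\ge M$ lies in $\Tr(\n)$. If $g\ne 0$, then its initial form is killed by $\delta$. By the choice of $M$, this form is the image under $\delta^{p-1}$ of a form of degree $v(g)-(p-1)e\ge 1$. By Lemma \ref{L6}, subtracting from $g$ the trace of a lift of the latter form gives an element of $R$ of larger valuation. We repeat this and pass to the limit.

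As $v(p)\ge M$, there exists $f\in\n$ with $\Tr(f)=p$. Then $1-f$ is a unit of trace $0$. It does not lie in $(\sigma-1)S$, which is contained in $\n$. Thus
$$H^1(G,S)=\Ker(\Tr)/(\sigma-1)S\ne 0,$$
and $R$ has depth $2$ by Lemma \ref{L5} (b). The two values of $\epsilon$ give the two examples. This completes the proof of Theorem \ref{T1}.\endproof

\section{A complement to Theorem \ref{T1}}\label{S7}

In characteristic $0$, the analogue of Theorem \ref{T1} (a) is a special case of a depth bound that holds in all dimensions at least $3$. Theorem \ref{T1} (b) and the next proposition show that no such bound holds in any positive characteristic. The construction is a local variant of Serre's quotients of hypersurfaces (see \cite{Se}). We include it to show the limits of Theorem \ref{T1} (a) and claim no priority for it.

\begin{prop}\label{P5}
For each $p\ge 5$ there exists a complete noetherian local UFD of characteristic $p$, dimension $p-1$ and depth $2$ whose residue field is $k$.
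\end{prop}

\noindent
{\bf Proof:} Let $q:=x_1\cdots x_p$, let $f:=q-\sum_{i=1}^p x_i^{p+1}$, and let $G$ act on $S:=k[[x_1,\ldots,x_p]]/(f)$ by permuting the variables cyclically.

We have $x_i\frac{\partial f}{\partial x_i}=q-x_i^{p+1}$. So at a singular point of $\Spec(S)$ all the $x_i^{p+1}$'s are equal to $q$, and then $0=f=q-pq=q$. Thus $S$ is a hypersurface of dimension at least $4$ with an isolated singularity. Such a ring is a UFD by Grothendieck's theorem (see \cite{G2}, Exp. XI, Cor. 3.14). On the line $x_1=\cdots=x_p$ the series $f$ restricts to $x_1^p$. So Lemma \ref{L5} applies.

The associated graded ring of $S$ is $k[x_1,\ldots,x_p]/(q)$. It has a basis formed by the monomials that omit some variable, and $G$ permutes freely those of positive degree. Hence $H^1(G,\n^j/\n^{j+1})=0$ for all $j\ge 1$, and successive approximation gives $H^1(G,1+\n)=0$. As $H^1(G,k^{\times})=0$, we get $H^1(G,S^{\times})=0$. On the other hand, $H^1(G,k)\simeq k$ is a direct summand of $H^1(G,S)$. By Lemma \ref{L5}, $S^G$ has the required properties.\endproof

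\medskip
We do not know whether, for $p\ge 7$, a complete local UFD of dimension $4$ with residue field $k$ has to be Cohen--Macaulay.

\end{document}
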